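\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Towers with polynomially many split primes]{On infinite class field towers with polynomially many split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ihara asked how many primes can split completely in an infinite unramified Galois extension of a global field. His inequality allows $O(x^{1/2})$ such primes of norm at most $x$, and Hajir, Maire and Ramakrishna showed that there can be infinitely many. We show that their number can grow like a power of $x$. Over every finite field we obtain a single tower with $x^{1/8-o(1)}$ completely split primes for all $x$, and $x^{1/4-o(1)}$ for arbitrarily large $x$. For number fields the same holds under GRH, and it holds unconditionally with the exponents halved.
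\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a prime power. The Ihara constant $A(q)$ is the upper limit of $\#\CX(\F_q)/g(\CX)$ over curves $\CX/\F_q$ whose genus tends to infinity. One has $A(q)\le\sqrt q-1$ \cite{DV}, with equality for square $q$ \cite{Ih81,TVZ}. Over prime fields, lower bounds such as those of Serre \cite{Se} and of Duursma and Mak \cite{DM} come from infinite unramified towers in which many rational places split completely. See \cite{Be} for a survey.

Behind the upper bound is an inequality that involves all primes. Let $K$ be a global field and $L/K$ an infinite unramified Galois extension. Write $N\fp$ for the norm of a prime $\fp$ of $K$, and $f(\fp)\le\infty$ for its residue degree in $L$. Ihara \cite{Ih83} proved that
\begin{equation}\label{eqIhara}
\sum_{f(\fp)<\infty}\frac{\log N\fp}{N\fp^{f(\fp)/2}-1}\le C_K,
\end{equation}
assuming the generalized Riemann hypothesis (GRH) if $K$ is a number field. For a function field of genus $g\ge2$ one can take $C_K=(g-1)\log q$, and the split places of degree one then give the bound $\sqrt q-1$ for the tower. Put
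\[
\pi_f(L/K;x)=\#\{\fp : N\fp\le x,\ f(\fp)\text{ divides }f\}.
\]
By \eqref{eqIhara}, the number $\pi_1(L/K;x)$ of completely split primes is $O(x^{1/2})$. The title of \cite{Ih83} asks how large it really can be.

In this paper we show that it can grow like a power of $x$. Our main tool is the following theorem. The notation is explained in Section \ref{seccft}.

\begin{theorem}\label{thmtower}
Let $K$ be a global field and $T$ a finite set of primes, which contains a rational place if $K$ is a function field. Suppose that the Galois group of the $(T,2)$-class field tower $M/K$ has generator rank $d\ge3$ and relation rank $r<d^2/4$. Then $M$ contains an infinite Galois extension $L/K$ with the following properties.
\begin{enumerate}
\item We have $\pi_{16}(L/K;y)\ge y/(\log y)^{1+o(1)}$ as $y\to\infty$. The same bound holds for $\pi_8(L/K;y)$ along a sequence $y\to\infty$.
\item If $K$ is a function field, or if GRH holds, then $\pi_{8}(L/K;y)\ge y^{1-o(1)}$ as $y\to\infty$. The same bound holds for $\pi_4(L/K;y)$ along a sequence $y\to\infty$.
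\end{enumerate}
\end{theorem}

A base change turns bounded residue degrees into complete splitting.

\begin{theorem}\label{thmsplit}
For every $q$ there is a function field $E$ with constant field $\F_q$ and an infinite unramified Galois extension $E_\infty/E$ such that
\[
\liminf_{x\to\infty}\frac{\log\pi_1(E_\infty/E;x)}{\log x}\ge\frac18,
\qquad
\limsup_{x\to\infty}\frac{\log\pi_1(E_\infty/E;x)}{\log x}\ge\frac14 .
\]
Under GRH the same holds for $E=\Q(\sqrt{-30030},\zeta_{17})$. Without GRH it holds for this field with $1/16$ and $1/8$ in place of $1/8$ and $1/4$.
\end{theorem}

For curves, we get one tower whose limit grows like a power of the size of the constant field.

\begin{theorem}\label{thmcurves}
For every $q$ there is a tower $\CX_0\leftarrow\CX_1\leftarrow\cdots$ of unramified covers of geometrically irreducible curves over $\F_q$, with $g(\CX_j)\to\infty$, such that the numbers $\lambda_n=\lim_j\#\CX_j(\F_{q^n})/g(\CX_j)$ satisfy
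\[
\lambda_{8n}\ge q^{n-o(n)}\quad\text{as }n\to\infty,\qquad
\lambda_{4n}\ge q^{n-o(n)}\quad\text{along a sequence }n\to\infty .
\]
\end{theorem}

The closest earlier result is due to Hajir, Maire and Ramakrishna \cite{HMR}, who showed that infinitely many primes can split completely. They cut a Golod--Shafarevich group by Frobenius elements lying ever deeper in the Zassenhaus filtration. This produces a very thin set of primes; see Remark \ref{remcompare}. For a large class of recursive towers, the splitting locus does not grow with the constant field at all \cite[Section 3.1]{Be}.

Cutting by powers of Frobenius elements also comes from \cite{HMR}. Weight functions, the weighted Schreier formula and the contraction of weights are due to Ershov and Jaikin-Zapirain \cite{Er,EJ}, and we reprove what we need. Our contribution is to contract at every step of the Frattini series. Each step then admits exponentially many new relations of bounded exponent, enough for all primes in a Chebotarev set up to a very large bound.

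We do not obtain a new bound for $A(q)$ itself, and Remark \ref{remdegone} explains the obstacle. We also leave open the gap between the exponents $1/4$ and $1/2$.

Section \ref{seccft} recalls the towers we start from. Sections \ref{secdef} and \ref{secrel} prove two inequalities for pro-$2$ groups. In Section \ref{secsplit} we construct $L$ and prove the theorems.

\section{The class field tower method}\label{seccft}

The $(T,2)$-class field tower of $K$ is the maximal unramified pro-$2$ extension $M/K$ in which the primes of $T$ split completely. Let $\Gamma=\Gal(M/K)$. Its generator rank and relation rank are $d=\dim H^1(\Gamma,\F_2)$ and $r=\dim H^2(\Gamma,\F_2)$. The hypothesis of Theorem \ref{thmtower} is the strict form of the Golod--Shafarevich criterion \cite{GS,Ko}. It holds whenever $d\ge5$ and $r\le d+1$. We use two standard examples.

For an imaginary quadratic field and $T=\varnothing$ one has $r\le d+1$ \cite{Ko}, and $d+1$ is the number of ramified primes. So the hypothesis holds for $\Q(\sqrt{-30030})$, where $d=5$.

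Now let $K$ be the function field of a curve over $\F_q$ with Jacobian $J$, and let $T$ consist of one rational place. The geometric pro-$2$ fundamental group has a presentation with generators $x_1,\dots,x_n$ and at most one relation: it is a surface group if $q$ is odd, and is free if $q$ is even. The Frobenius $\varphi$ at $T$ acts on it, and $\Gamma$ is obtained by adding the $n$ relations $\varphi(x_j)=x_j$. Hence $r\le d+1$. By class field theory $d$ is the $2$-rank of $J(\F_q)$. By genus theory this is as large as we like for a quadratic extension of $\F_q(z)$ that is ramified at $\infty$ and at many other places \cite{NX}. So examples exist over every $\F_q$. Since a rational place splits, $M$ has constant field $\F_q$.

\section{Lower bound for the weighted deficiency}\label{secdef}

\subsection{Weight functions}

Subgroups are always closed. For a pro-$2$ group $G$ we write $\Phi(G)$ for the Frattini subgroup, which is generated by the squares. We write $\nc{R}_G$ for the normal closure of a subset $R$.

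Let $F$ be the free pro-$2$ group on a finite set $X$. It embeds in the units of the ring of noncommutative power series over $\F_2$ in variables $\xi_x$, by $x\mapsto1+\xi_x$. Choose numbers $W(x)\in(0,1)$ for $x\in X$. The weight of a monomial $\xi_{x_1}\cdots\xi_{x_n}$ is $W(x_1)\cdots W(x_n)$. The weight of a nonzero series is the largest weight of a monomial occurring in it, and its \emph{leading form} is the sum of its monomials of that weight. For $g\in F$ let $W(g)$ be the weight of $g-1$, with $W(1)=0$. We call $W$ a \emph{weight function} with respect to $X$. Since
\begin{equation}\label{eqcomm}
[g,h]-1=g^{-1}h^{-1}\bigl((g-1)(h-1)-(h-1)(g-1)\bigr),
\end{equation}
we have $W([g,h])\le W(g)W(h)$. The linear part of $g-1$ gives the class of $g$ in $F/\Phi(F)$.

For a finite family $Y$ in $F$ put $W(Y)=\sum_{y\in Y}W(y)$. A \emph{weighted presentation} of a group $G$ is a triple $(X,R,W)$ with $R$ finite and $G\cong F/\nc{R}_F$. Its \emph{deficiency} is
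\[
\delta=W(X)-W(R).
\]

\begin{lemma}\label{lemspan}
If $Y$ spans $F/\Phi(F)$, then $W(Y)\ge W(X)$. In particular, a group that has a weighted presentation with $\delta>0$ is nontrivial.
\end{lemma}

\begin{proof}
Let $\alpha>0$. An element of weight less than $\alpha$ lies, modulo $\Phi(F)$, in the span of the $x\in X$ with $W(x)<\alpha$. So $Y$ has at least as many members of weight $\ge\alpha$ as $X$ has. Integrate over $\alpha$. For the last statement take $Y=R$.
\end{proof}

\subsection{Passing to open subgroups}

\begin{lemma}\label{lemindex2}
Let $F'\subset F$ have index $2$. There are an element $x\in F\setminus F'$ and a basis $X'$ of $F'$ such that $W|_{F'}$ is a weight function with respect to $X'$ and
\[
W(X')-1=(1+W(x))(W(X)-1).
\]
\end{lemma}

\begin{proof}
Choose $x\in X\setminus F'$ of least weight. Replace every other $y\in X\setminus F'$ by $yx$, and give it the weight $W(y)$. Neither this substitution nor its inverse raises the weight of a monomial, so the function $W$ is unchanged. We may therefore assume $X\setminus\{x\}\subset F'$. Then
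\[
X'=\{x^2\}\cup\{y,\ [y,x] : y\in X\setminus\{x\}\}
\]
is a basis of $F'$. By \eqref{eqcomm}, the leading forms of $x^2-1$, $y-1$ and $[y,x]-1$ are
\[
\xi_x^2,\qquad \xi_y,\qquad \xi_y\xi_x+\xi_x\xi_y .
\]
With $w=W(x)$ this gives $W(X')=w^2+(1+w)(W(X)-w)$, which is the stated formula.

Order the monomials of each length lexicographically, with $\xi_x$ as the last letter. The first monomial of a product of the above forms is the corresponding product of the words $\xi_x^2$, $\xi_y$, $\xi_y\xi_x$. Such a product determines its factors, as one sees from the parity of the run of letters $\xi_x$ after each $\xi_y$. So distinct products of the leading forms are linearly independent. It follows that a power series in the elements $x'-1$, $x'\in X'$, has the same weight whether it is computed with respect to $X'$ or to $X$.
\end{proof}

\begin{prop}[Weighted Schreier formula]\label{propschreier}
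Let $F'\subset F$ be normal of index $2^n$. There are elements $x_1,\dots,x_n\in F\setminus F'$ that generate $F/F'$, and a basis $X'$ of $F'$, such that the following hold with $\iota=\prod_j(1+W(x_j))$.
\begin{enumerate}
\item $W|_{F'}$ is a weight function with respect to $X'$, and $W(X')-1=\iota\,(W(X)-1)$.
\item For every finite $R\subset F'$ there is a finite $R'\subset F'$ with $\nc{R'}_{F'}=\nc{R}_F$ and $W(R')\le\iota\,W(R)$.
\end{enumerate}
\end{prop}

\begin{proof}
Join $F$ to $F'$ by a chain of subgroups, each of index $2$ in the previous one, and apply Lemma \ref{lemindex2} at each step. Let $x_j$ be the element chosen at step $j$. At that step replace each relation $\rho$ by the pair $\rho$, $[\rho,x_j]$. This preserves the normal closure, and multiplies the total weight by at most $1+W(x_j)$.
\end{proof}

Thus $F'/\nc{R}_F$ has a weighted presentation whose deficiency $\delta'$ satisfies
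\begin{equation}\label{eqschreier}
\delta'-1\ge\iota\,(\delta-1),\qquad \log_2\iota\ge\sum_jW(x_j).
\end{equation}
The second inequality holds because $1+w\ge2^w$ for $0\le w\le1$.

\begin{cor}[Golod--Shafarevich]\label{corGS}
Every weighted presentation of a finite group has $\delta\le1$.
\end{cor}

\begin{proof}
Take $F'=\nc{R}_F$. If $\delta>1$, then \eqref{eqschreier} gives a presentation of the trivial group with $\delta'>1$, contrary to Lemma \ref{lemspan}.
\end{proof}

\subsection{A subgroup of large deficiency}

\begin{lemma}\label{lemcount}
Let $F$ have rank $d$, and let $N\subset F$ be normal of index $2^n$. Then $\dim N/N^2[N,F]\le d(n+1)$. Hence every set that generates $N$ as a normal subgroup contains at most $d(n+1)$ elements that already do so.
\end{lemma}

\begin{proof}
A set generates $N$ normally if and only if it spans $N/N^2[N,F]$. We use induction on $n$, the case $n=0$ being clear. Choose a normal subgroup $N_1\supset N$ with $[N_1:N]=2$. It has normal generators $a_1,\dots,a_k$ with $k\le dn$, and we may assume that only $a_1$ lies outside $N$. Then $N$ is normally generated by $a_1^2,a_2,\dots,a_k$ and the $d$ commutators $[a_1,x]$, $x\in X$.
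\end{proof}

\begin{theorem}\label{thmstart}
Let $\Gamma$ be a pro-$2$ group with $d\ge3$ and $r<d^2/4$, and let $B>0$. Then some open normal subgroup $H\subset\Gamma$ has a weighted presentation with
\[
\delta\ge B\,(1+\log_2[\Gamma:H]).
\]
\end{theorem}

\begin{proof}
Take a minimal presentation $\Gamma=F/\nc{R}_F$, so that $R\subset\Phi(F)$. Let $W_t$ give every generator the weight $t$. The resulting deficiency $\delta_t$ is at least $dt-rt^2$, which exceeds $1$ at $t=2/d$. So we can fix $0<s<t<1$ with $\delta_s>1$ and $\delta_t>1$.

Let $F_n$ be the normal subgroup of those $g$ for which $g-1$ has no monomial of length less than $n$. Its index is at most $2^{d^n}$. Put $F'=F_n\nc{R}_F$ and write $[F:F']=2^{e}$, so that $e\le d^n$. By Lemma \ref{lemcount}, the finite group $F/F'$ is presented by $R$ and at most $d(e+1)$ elements of $F_n$. Corollary \ref{corGS} for $W_s$ gives
\[
d(e+1)s^n\ge\delta_s-1 .
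\]
Hence $et^n$ grows at least exponentially with $n$.

Now apply Proposition \ref{propschreier} to $F'$ and $W_t$. Each $x_j$ lies outside $F_n$, so $W_t(x_j)>t^n$. By \eqref{eqschreier}, the group $H=F'/\nc{R}_F$ has a weighted presentation of deficiency at least $(\delta_t-1)2^{et^n}$. For large $n$ this exceeds $B(1+d^n)\ge B(1+e)$.
\end{proof}

\section{Adding exponentially many relations}\label{secrel}

The next inequality drives the construction. Its conclusion has the same form as its hypothesis, so it can be iterated.

\begin{theorem}\label{thmstep}
Let $G$ have a weighted presentation with $\delta\ge D\ge3$. Let $v_1,\dots,v_k\in\Phi(G)$ be arbitrary, with $k\le2^{D/2}$. Then
\[
\Phi(G)/\nc{v_1^2,\dots,v_k^2}_G
\]
has a weighted presentation of deficiency at least $2^{D/2}$.
\end{theorem}

\begin{proof}
Let $(X,R,W)$ be the given presentation, and put $c=2^{D/2}$.

\textbf{(Step 1: Pass to the Frattini subgroup.)} Apply Proposition \ref{propschreier} to the preimage $F'=\Phi(F)\nc{R}_F$ of $\Phi(G)$. The elements $x_j$ together with $R$ span $F/\Phi(F)$. So $\sum_jW(x_j)\ge\delta$ by Lemma \ref{lemspan}, and \eqref{eqschreier} gives $\iota\ge2^\delta\ge c^2$. We obtain a presentation $(X',R')$ of $\Phi(G)$ with
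\[
W(X')-W(R')\ge\iota\,(\delta-1)\ge2\iota .
\]

\textbf{(Step 2: Rewrite the new relations.)} Lift each $v_j$ to $F'$, and let $Q$ be the family of squares of the lifts. Then $W(Q)\le k\le c$. Proposition \ref{propschreier}(2) gives a family $Q'$ with $\nc{Q'}_{F'}=\nc{Q}_F$ and $W(Q')\le\iota c$. The group in the theorem is presented by $(X',R'\cup Q')$. The subgroup $\Phi(F')$ contains $Q$ and is normal in $F$, so $Q'\subset\Phi(F')$.

\textbf{(Step 3: Contract the weights.)} Let $W'$ be the weight function on $F'$ with $W'(x')=W(x')/c$ for $x'\in X'$. Recall that $W|_{F'}$ is also a weight function with respect to $X'$. Passing from $W$ to $W'$ divides the weight of a monomial of length $n$ in this basis by $c^n$. Hence $W'(g)\le W(g)/c$ for all $g\in F'$. If $g\in\Phi(F')$, then $g-1$ has no linear part, and $W'(g)\le W(g)/c^2$. Therefore
\[
W'(X')-W'(R')-W'(Q')\ge\frac{2\iota}{c}-\frac{\iota c}{c^2}=\frac{\iota}{c}\ge c. \qedhere
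\]
\end{proof}

\section{New lower bounds for the number of split primes}\label{secsplit}

\subsection{Preliminaries}

Let $K$, $T$ and $M$ be as in Theorem \ref{thmtower}. Let $E/K$ be a fixed finite cyclic extension linearly disjoint from $M$, possibly $E=K$, and let $\sigma\in\Gal(E/K)$. Implied constants may depend on $K$ and $E$.

\begin{prop}\label{propcheb}
Let $\Lambda\subset M$ be Galois of degree $m$ over $K$, and let $y$ be large. Suppose that
\begin{enumerate}
\item $m\le(\log y)^{1/4}$, or
\item $m\le y^{1/3}$, and either $K$ is a function field or GRH holds.
\end{enumerate}
Then $\gg y/(m\log y)$ primes of $K$ of norm at most $y$ split completely in $\Lambda$ and have Frobenius $\sigma$ in $E$. If $K$ is a function field, $E=K$ and $y=q^n$, they can be taken of degree exactly $n$.
\end{prop}

\begin{proof}
We count the primes with Frobenius $(1,\sigma)$ in $\Omega=\Lambda E$. Note that $\Omega/E$ is unramified of degree $m$.

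For function fields, $\Omega$ has genus $O(m)$ and the same constant field as $E$, say $\F_{q^b}$. Let $n$ lie in the residue class modulo $b$ determined by $\sigma$. By the effective Chebotarev theorem \cite{MS}, the number of such places of degree $n$ is $bq^n/(n[\Omega:K])+O(q^{n/2})$. Take the largest such $n$ with $q^n\le y$.

For number fields, $\Omega$ has degree $n_\Omega=O(m)$, and its discriminant satisfies $\log|d_\Omega|=O(m)$. The main term is $\operatorname{Li}(y)/[\Omega:K]$. Under GRH the error is $O(y^{1/2}\log y)$ \cite{LO}, which settles (2). Unconditionally, for $\log y\ge10n_\Omega(\log|d_\Omega|)^2$, the error is
\[
O\bigl(y^{\beta}+y\exp(-c_0\sqrt{(\log y)/n_\Omega})\bigr),
\]
where $c_0>0$ is absolute and $\beta$ is the possible exceptional zero of $\zeta_\Omega$ \cite{LO}. This zero is real and simple. By Stark's theorem \cite[Theorem 3]{St}, it is a zero of the zeta function of a subfield of degree at most $2$ over $K$. These subfields have bounded discriminant, so only finitely many occur, and $\beta$ is bounded away from $1$. This settles (1).
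\end{proof}

\subsection{Construction of the tower and the proof of Theorem \ref{thmtower}}

Let $\Gamma=\Gal(M/K)$, and fix a Frobenius element $u_\fp\in\Gamma$ for each prime $\fp$. Choose $C$ such that $K$ has at most $Cy$ primes of norm at most $y$, for all $y\ge1$.

By Theorem \ref{thmstart}, there is an open normal subgroup $H_0$ of some index $m_0$ that has a weighted presentation of deficiency $D_0\ge8\log_2m_0$. We can take $D_0\ge3$ so large that all $D\ge D_0$ satisfy
\begin{equation}\label{eqlarge}
2^{D/8}\ge C,\qquad 2^{D/2}\ge2D,\qquad 2^{3D/8}\ge8(d+1).
\end{equation}
Put
\[
D_{i+1}=2^{D_i/2},\qquad y_i=2^{D_i/4}.
\]
Starting from $N_0=1$, we construct normal subgroups $N_i\subset H_i$ of $\Gamma$, with $N_i$ increasing and $H_i$ decreasing, such that
\begin{itemize}
\item[(a)] $H_i/N_i$ has a weighted presentation of deficiency at least $D_i$;
\item[(b)] the index $m_i=[\Gamma:H_i]$ is at most $2^{D_i/8}$.
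\end{itemize}

Suppose this has been done up to $i$. Put $H_{i+1}=\Phi(H_i)N_i$. Thus squaring maps $H_j$ into $H_{j+1}$ for every $j\le i$. Consider the primes $\fp$ such that $N\fp\le y_i$ and $u_\fp\in H_{i-a}$ for some $a\in\{0,1,2\}$ with $a\le i$. For each of them take the least such $a$ and put
\[
v_\fp=u_\fp^{2^{a+1}}\in H_{i+1}.
\]
Let $N_{i+1}$ be the normal subgroup of $\Gamma$ generated by $N_i$ and the elements $v_\fp^2$. It lies in $H_{i+1}$.

To check (a), conjugate the $v_\fp$ by coset representatives of $H_i$ in $\Gamma$. This gives at most
\[
Cy_im_i\le2^{D_i/8+D_i/4+D_i/8}=2^{D_i/2}
\]
elements of the Frattini subgroup $H_{i+1}/N_i$ of $G=H_i/N_i$. The normal closure of their squares in $G$ is $N_{i+1}/N_i$. So Theorem \ref{thmstep} gives (a) for $i+1$.

To check (b), note that $H_i$ is generated by at most $dm_i$ elements. Hence $m_{i+1}\le m_i2^{dm_i}$, and
\begin{equation}\label{eqindex}
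\log_2m_{i+1}\le(d+1)m_i\le(d+1)D_{i+1}^{1/4}.
\end{equation}
By \eqref{eqlarge} this is at most $D_{i+1}/8$. This completes the induction.

Let $L$ be the field fixed by all the $N_i$. Each $N_j$ lies in each $H_i$. By (a) and Lemma \ref{lemspan}, the group $H_i/N_i$ is nontrivial, so $H_{i+1}\ne H_i$. Hence $L/K$ is an infinite Galois extension. By construction, for $i\ge2$ and $a\in\{0,1,2\}$,
\begin{equation}\label{eqorder}
N\fp\le y_i\ \text{ and }\ u_\fp\in H_{i-a}\quad\Longrightarrow\quad f(\fp)\mid2^{a+2}.
\end{equation}
Moreover $\log m_i=o(D_i)$ by \eqref{eqindex}. Since $\log_2y_i=D_i/4$ and $D_i=y_{i-1}^2$, it follows that
\begin{equation}\label{eqsmall}
m_i=y_i^{o(1)},\qquad m_{i-1}=(\log y_i)^{o(1)}.
\end{equation}

Now apply Proposition \ref{propcheb} to the fixed field of $H_{i-a}$. By \eqref{eqorder} and \eqref{eqsmall} we have the following four cases.
\[
\begin{array}{c|c|c|c|c}
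\text{range of }y & a & f(\fp)\text{ divides} & m_{i-a} & \text{number of primes}\\ \hline
y_{i-1}<y\le y_i & 2 & 16 & (\log y)^{o(1)} & y/(\log y)^{1+o(1)}\\
y=y_i & 1 & 8 & (\log y)^{o(1)} & y/(\log y)^{1+o(1)}\\
y_{i-1}<y\le y_i & 1 & 8 & y^{o(1)} & y^{1-o(1)}\\
y=y_i & 0 & 4 & y^{o(1)} & y^{1-o(1)}
\end{array}
\]
The first two rows use case (1) of the proposition, and the last two use case (2). This proves Theorem \ref{thmtower}. The counts remain valid if we also prescribe the Frobenius $\sigma$ in $E$. \qed

\subsection{Proofs of Theorems \ref{thmsplit} and \ref{thmcurves}}

\begin{proof}[Proof of Theorem \ref{thmsplit}]
Let $K$ be one of the fields of Section \ref{seccft}. Let $E/K$ be cyclic of degree $16$ and totally ramified at some prime, so that it is linearly disjoint from $M$. For $K=\Q(\sqrt{-30030})$ take $E=K(\zeta_{17})$. For a function field such an $E$ exists by class field theory, and it has constant field $\F_q$. Then $E_\infty=LE$ is an infinite unramified Galois extension of $E$.

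Let $f\in\{4,8,16\}$, and choose $\sigma$ of order exactly $f$. Suppose that $\fp$ has Frobenius $\sigma$ in $E$ and that $f(\fp)\mid f$. A prime of $E$ above $\fp$ has norm $N\fp^f$. Its Frobenius in $\Gal(E_\infty/E)=\Gal(L/K)$ is conjugate to the image of $u_\fp^f$, which is trivial. So it splits completely. The four bounds now follow from the four rows of the table, with $x=y^f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcurves}]
Let $K$ be a function field from Section \ref{seccft}, of genus $g$. Let $\CX_j$ be the curve corresponding to the fixed field of $H_j$. It is geometrically irreducible, and $g(\CX_j)-1=m_j(g-1)$. The ratio $\#\CX_j(\F_{q^n})/m_j$ is nonincreasing in $j$, so $\lambda_n$ exists.

A place of degree $n$ with $f(\fp)\mid f$ contributes $nm_j$ points to $\CX_j(\F_{q^{fn}})$, and so contributes $n/(g-1)$ to $\lambda_{fn}$. We count such places by \eqref{eqorder}, \eqref{eqsmall} and the last statement of Proposition \ref{propcheb}. For $f=8$ there are $q^{n-o(n)}$ of them for all large $n$. For $f=4$ there are $q^{n-o(n)}$ of them when $n=\lfloor\log_qy_i\rfloor$.
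\end{proof}

\begin{remark}\label{remcompare}
We compare the construction with cutting along the Zassenhaus filtration, which keeps one weight $W_t$ throughout. By the proof of Theorem \ref{thmstart}, the logarithm of the index of the $n$-th term of that filtration grows exponentially with $n$. So among the primes of norm at most $y$, the Chebotarev theorem supplies Frobenius elements only up to depth $O(\log\log y)$. The resulting bound for the weight of $u_\fp^f$ is a negative power of $\log y$. For fixed $f$, the Golod--Shafarevich inequality then leaves room for $(\log y)^{O(1)}$ relations. In Theorem \ref{thmstep}, squaring once moves an element into $\Phi(G)$ at no cost in density, and the deficiency there is exponentially larger. Squaring again makes the relation quadratic in the new generators, so that it gains from the contraction.
\end{remark}

\begin{remark}\label{remdegone}
The method needs the relations to be powers, whereas a lower bound for $A(q)$ over a prime field needs the relations $u_\fp$ themselves. For those, group theory alone cannot give more than a logarithm. Let $u_1,\dots,u_N$, $N\ge2$, be independent Haar-random elements of a free pro-$2$ group of rank $d$. Put $n=\lceil2\log_2N\rceil$ and $k=4dn$. By Lemma \ref{lemcount} there are at most $2^{dn^2}$ normal subgroups of index $2^n$. The probability that one of them contains $k$ of the $u_j$ is at most $2^{dn^2}N^k2^{-nk}\le2^{-dn^2}$. Outside this event, every infinite quotient kills fewer than $k=O(d\log N)$ of the $u_j$. This has the same shape as Serre's bound $A(q)\gg\log q$. It is a statement about random elements, and gives no upper bound for $A(q)$.
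\end{remark}

\begin{thebibliography}{99}

\bibitem{Be} P. Beelen, \emph{A survey on recursive towers and Ihara's constant}, arXiv:2203.03310.

\bibitem{DV} V. G. Drinfeld and S. G. Vl\u{a}du\c{t}, \emph{The number of points of an algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\bibitem{DM} I. Duursma and K.-H. Mak, \emph{On lower bounds for the Ihara constants $A(2)$ and $A(3)$}, Compos. Math. \textbf{149} (2013), 1108--1128.

\bibitem{Er} M. Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra Comput. \textbf{22} (2012), 1230001.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. \textbf{677} (2013), 71--134.

\bibitem{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem{HMR} F. Hajir, C. Maire and R. Ramakrishna, \emph{Cutting towers of number fields}, Ann. Math. Qu\'ebec \textbf{45} (2021), 321--345.

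\bibitem{Ih81} Y. Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 721--724.

\bibitem{Ih83} Y. Ihara, \emph{How many primes decompose completely in an infinite unramified Galois extension of a global field?}, J. Math. Soc. Japan \textbf{35} (1983), 693--709.

\bibitem{Ko} H. Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields (Durham, 1975), Academic Press, 1977, 409--464.

\bibitem{MS} V. K. Murty and J. Scherk, \emph{Effective versions of the Chebotarev density theorem for function fields}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{319} (1994), 523--528.

\bibitem{NX} H. Niederreiter and C. Xing, \emph{Rational points on curves over finite fields: theory and applications}, Cambridge University Press, 2001.

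\bibitem{Se} J.-P. Serre, \emph{Rational points on curves over finite fields}, Documents Math\'ematiques 18, Soc. Math. France, 2020.

\bibitem{St} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

\bibitem{TVZ} M. A. Tsfasman, S. G. Vl\u{a}du\c{t} and T. Zink, \emph{Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound}, Math. Nachr. \textbf{109} (1982), 21--28.

\end{thebibliography}

\end{document}
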